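\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cD}{\overline{\Delta}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem*{definition}{Definition}
\newtheorem*{splitting}{Splitting Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\begin{document}
\title{Holomorphic Images of $\C^n$ are Oka Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a connected complex manifold is Oka if and only if it is
strongly dominable, and if and only if it is a holomorphic image of
$\C^n$. We also construct a discrete subset of $\C^n$ whose complement
is Oka, but receives no locally biholomorphic map from $\C^n$.
\end{abstract}
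\maketitle

\section{Introduction}
Rosay and Rudin \cite{RR} found discrete subsets of $\C^n$ which no
non-degenerate entire map can avoid, and Winkelmann \cite{W} showed that
every Stein manifold contains such sets. Their complements fail to be
Oka for a simple reason: there are too few entire maps. We study whether
this is the only way in which the Oka property can fail.

\begin{definition}
Let $Y$ be a complex manifold of dimension $n$.
\begin{enumerate}
\item
$Y$ satisfies $\mathrm{CAP}_k$ if every holomorphic map from a
neighbourhood of a compact convex set $K\subset\C^k$ to $Y$ is a uniform
limit on $K$ of holomorphic maps $\C^k\to Y$. It is \emph{Oka} if this
holds for all $k$.
\item
$Y$ is \emph{dominable at} $y$ if some holomorphic map $F:\C^n\to Y$
with $F(0)=y$ has rank $n$ at $0$. It is \emph{strongly dominable} if it
is dominable at every point.
\end{enumerate}
\end{definition}

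By a theorem of Forstneri\v c, maps from Stein manifolds to Oka
manifolds obey the Oka principle (\cite{F2}, \cite{F4}). The following
results relate the Oka property to weaker conditions.
\begin{enumerate}
\item
A connected Oka manifold of dimension $n$ is strongly dominable, and it
is the image of a holomorphic map from $\C^n$
(Forstneri\v c, \cite[Theorem 1.1]{F3}).
\item
If $Y$ is dominable outside a closed set of vanishing
$(2n-1)$-dimensional Hausdorff measure, then maps from open
\emph{Riemann surfaces} to $Y$ obey the Oka principle with approximation
(Alarc\'on and Forstneri\v c, \cite{AF}).
\item
A manifold covered by \emph{Zariski} open Oka subsets is Oka
(Kusakabe, \cite{K}). By a recent extension theorem, one dense Zariski
open Oka subset suffices; it is quoted and applied in
\cite[proof of Proposition 8.8]{ADGWX}.
\end{enumerate}

It has been an open problem whether strong dominability implies the Oka
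property (see \cite{FL} and \cite[Chapter 7]{F4}). Forstneri\v c also
asked whether the conditions $\mathrm{CAP}_k$ stabilize \cite{F2}.
We answer both questions affirmatively.

\begin{theorem}\label{th-main}
For a connected complex manifold $Y$ of dimension $n>0$ the following
are equivalent:
\begin{enumerate}
\item $Y$ is Oka.
\item $Y$ satisfies $\mathrm{CAP}_n$.
\item $Y$ is strongly dominable.
\item $Y$ is dominable at all points outside a set of vanishing
$(2n-1)$-dimensional Hausdorff measure.
\item There is a surjective holomorphic map $\C^N\to Y$ for some $N$.
\end{enumerate}
\end{theorem}

\begin{corollary}
A connected complex manifold $Y$ of dimension $n$ is Oka in each of the
following cases:
\begin{enumerate}
\item $Y$ is a union of open Oka subsets.
\item $Y$ is a holomorphic image of a connected Oka manifold.
\item $Y\setminus Z$ is Oka for a closed set $Z$ of vanishing
$(2n-1)$-dimensional Hausdorff measure.
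\item $Y$ is dominable at one point and $Aut(Y)$ acts transitively.
\end{enumerate}
\end{corollary}

In the theorem, $\mathrm{CAP}_{n-1}$ would not suffice, and neither
would dominability at one point (ex.~\ref{ex-cap}, ex.~\ref{ex-dom}).
Furthermore, the dominating maps cannot in general be chosen unramified.

\begin{theorem}\label{th-discrete}
For every $n\ge2$ there is a closed discrete set $D\subset\C^n$ such
that $\C^n\setminus D$ is Oka, but $D$ meets the image of every locally
biholomorphic map $\C^n\to\C^n$.
\end{theorem}

Since $\C^n\setminus D$ is parallelizable, the Oka principle therefore
fails for equidimensional immersions into Oka manifolds, even when the
source is $\C^n$.

Theorem~\ref{th-discrete} uses the trapping argument of \cite{RR} and
\cite[Lemmas 3 and 4]{W}. There one condition on a map, passed down a
chain of estimates, confines the map to a prescribed bounded region.
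For theorem~\ref{th-main} we construct maps which are
trapped on purpose. After a change of coordinates, a bound on the first
coordinate confines a point of an arbitrarily large polydisc to a fixed
small one. The rest of the large polydisc is cut into chambers by thin
walls. The walls of each chamber are sent close to a single slice of the
small polydisc, and this permits an induction on the dimension.

Several tools are borrowed. For Riemann surfaces, the idea of cutting
the boundary into short arcs and using one dominating map for each arc
is due to \cite{AF}. Shears by high powers were used by Stens\o nes
\cite{St} and Globevnik \cite{Gl} to control the shape of
Fatou--Bieberbach domains. The gluing technique is that of Gromov and
Forstneri\v c (\cite{Gr}, \cite{F1}, \cite{F4}), and convex sets are
enlarged one face at a time as in \cite{F2} and \cite{K}.

Theorem~\ref{th-main} and its corollary are proved in
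\S\ref{sect-convex}, theorem~\ref{th-discrete} in \S\ref{sect-discrete}.

\section{Good maps}
Throughout, $Y$ is a connected complex manifold of dimension $n>0$ with
a complete Riemannian distance. We use the maximum norm on $\C^N$ and
write $\Delta_r^N=\{z:|z|<r\}$ and $\Delta^N=\Delta_1^N$. A map is
\emph{holomorphic on} a compact set if it is holomorphic on some
neighbourhood of it. For $X\subset\C^N$, $E\subset\C$ and $c\in\C$ we put
\[
X_E=\{z\in X:z_1\in E\},\qquad X_c=X_{\{c\}}.
\]

\begin{definition}
A holomorphic map $\sigma:U\to Y$ on an open set $U\subset\C^M$ is
\emph{approximable} if, for every compact $L\subset U$ and every $R$
with $L\subset\Delta_R^M$, it is a uniform limit on $L$ of holomorphic
maps $\Delta_R^M\to Y$.

An open set $\Omega\subset\C^N\times Y$ is \emph{good} if there are an
approximable map $\sigma:U\to Y$ and a holomorphic map $\Phi:\Omega\to U$
such that
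\[
\sigma(\Phi(z,y))=y\qquad\text{for all }(z,y)\in\Omega .
\]
A map $f$ to $Y$ which is holomorphic on a compact set $K\subset\C^N$ is
\emph{good on $K$} if $\{(z,f(z)):z\in K\}$ lies in a good open set.
\end{definition}

For $N=0$ this defines \emph{good points} of $Y$. If $Y$ is dominable at
$y$, then $y$ is good: take for $\sigma$ the dominating map and for
$\Phi$ a local inverse.

\begin{lemma}\label{le-good}
Let $f$ be good on $K\subset\C^N$.
\begin{enumerate}
\item
$f$ is good on a compact neighbourhood of $K$.
\item
Let $\psi$ and $g$ be holomorphic on a compact set $K'\subset\C^{N'}$,
with $\psi(K')\subset K$ and $g(z)=f(\psi(z))$ for $z\in K'$. Then $g$
is good on $K'$.
\item
If $K$ is polynomially convex, then $f$ is approximable on a
neighbourhood of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega,\Phi,\sigma,U$ be as in the definition. Assertion (1) holds
because $\Omega$ is open. For (2) use the open set
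$\{(z,y):(\psi(z),y)\in\Omega\}$ and the map $\Phi(\psi(z),y)$.

For (3) choose a polynomially convex compact neighbourhood $K_1$ of $K$
on which $\varphi(z)=\Phi(z,f(z))$ is holomorphic. Then
$f=\sigma\circ\varphi$. Let $L\subset U$ be a compact neighbourhood of
$\varphi(K_1)$. By the Oka--Weil theorem there is a polynomial map
$\varphi'$ close to $\varphi$ on $K_1$, with $\varphi'(K_1)\subset L$.
Given $R$, choose a map $\sigma'$ which is close to $\sigma$ on $L$ and
holomorphic on a polydisc containing $L\cup\varphi'(\cD_R^N)$. Then
$\sigma'\circ\varphi'$ is the required approximation.
\end{proof}

Note that in (2) equality is needed only at the points of $K'$. For
instance, if $f(c,\cdot)$ is good on $K\subset\C^{N-1}$, then $f$ is
good on $\{c\}\times K$.

The first two parts of the next lemma are standard
(cf.~\cite[Lemma 5.10.4]{F4}).

\begin{lemma}\label{le-spray}
Let $f$ be a map to $Y$ which is holomorphic on a polynomially convex
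compact set $K\subset\C^N$.
\begin{enumerate}
\item
There are a Stein neighbourhood $V$ of $K$, a polydisc $W\subset\C^\nu$
about $0$, a holomorphic map $s:V\times W\to Y$ with $s(\cdot,0)=f$, and
a holomorphic subbundle $E\subset V\times\C^\nu$ such that
$\partial_ts(z,0):E_z\to T_{f(z)}Y$ is an isomorphism for all $z\in V$.
\item
If $K$ is convex, one can take $\nu=n$. We then call $s$ a
\emph{thickening} of $f$.
\item
If a thickening of $f$ is approximable on a neighbourhood of
$K\times\{0\}$, then $f$ is good on $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Siu's theorem \cite{Siu}, the graph of $f$ over a Stein neighbourhood
of $K$ has a Stein neighbourhood in $\C^N\times Y$. On it there are
finitely many holomorphic vector fields tangent to $Y$ which span $TY$
along the graph over $K$. Composing their flows and shrinking $V$ gives
$s$ with $\partial_ts(z,0)$ surjective. Since $V$ is Stein, the kernel
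has a holomorphic complement $E$.

If $K$ is convex, take $V$ convex. Then $E$ is trivial by Grauert's
theorem. Restricting $s$ to $E$ and shrinking $V$ and $W$ gives (2).

In (3), the map $(z,t)\mapsto(z,s(z,t))$ is biholomorphic from a
neighbourhood of $K\times\{0\}$ onto a neighbourhood $\Omega$ of the
graph of $f|_K$. Take for $\Phi$ its inverse, and $\sigma=s$.
\end{proof}

\section{Preparations}
First we give the change of coordinates which traps a large polydisc.

\begin{lemma}\label{le-trap}
Let $0<a<b$ and $R>0$. For $m\ge1$ define $\xi:\C^N\to\C^N$ by
\[
\xi_N=z_N,\qquad \xi_j=z_j+(\xi_{j+1}/a)^m\quad(j=N-1,\dots,1).
\]
Then $\xi$ is a polynomial automorphism, and $\xi$ and $\xi^{-1}$ tend
to the identity locally uniformly on $\Delta_a^N$ as $m\to\infty$. For
all large $m$,
\[
z\in\cD_R^N,\quad|\xi_1(z)|\le b
\quad\Longrightarrow\quad \xi(z)\in\cD_b^N .
\]
\end{lemma}
\begin{proof}
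The inverse is given by $z_j=\xi_j-(\xi_{j+1}/a)^m$. Its convergence is
clear, and that of $\xi$ follows by descending induction on $j$. Let $m$
be so large that $a(b+R)^{1/m}\le b$. If $|z|\le R$ and $|\xi_j|\le b$,
then $|\xi_{j+1}/a|^m\le b+R$, hence $|\xi_{j+1}|\le b$. So the bound
passes from $\xi_1$ to all coordinates.
\end{proof}

We need the following result of Forstneri\v c
(\cite[Theorem 4.1]{F1}; see also \cite[\S9.7]{F4}).

\begin{splitting}
Let $A,B\subset\C^M$ be compact sets such that $A$, $B$, $A\cap B$ and
$A\cup B$ have bases of Stein neighbourhoods and
$\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let
$\widetilde C$ be an open neighbourhood of $A\cap B$.

Then there are open neighbourhoods $A'$, $B'$, $C'$ of $A$, $B$,
$A\cap B$ with the following property. For every $\varepsilon>0$, every
injective holomorphic map $\gamma:\widetilde C\to\C^M$ sufficiently
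close to the identity satisfies $\gamma=\beta\circ\alpha^{-1}$ on $C'$,
where $\alpha:A'\to\C^M$ and $\beta:B'\to\C^M$ are injective,
holomorphic and $\varepsilon$-close to the identity.
\end{splitting}

The next proposition extends a map in the direction of the first
coordinate. It is essential that $X$ may be arbitrarily large away from
$X_G$.

\begin{proposition}\label{prop-ext}
Let $X\subset\C^N$ be compact and polynomially convex, let
$T\subset\C^N$ be compact and convex, and let $G\subset\C$ be a compact
convex set with interior points. Assume that $X_{G'}\subset T$ for some
neighbourhood $G'$ of $G$. Let $f$ be a map to $Y$, holomorphic on $T$.
Assume that for every $c\in\partial G$ the slice $T_c$ is non-empty and
$f$ is good on $T_c$.

Then $f$ is a uniform limit on $X_G$ of maps to $Y$ which are
holomorphic on $X$.
\end{proposition}
\begin{proof}
\emph{Step 1: the walls.}
We may assume that $0$ is an interior point of $G$. By
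lemma~\ref{le-good}(1) and compactness there is an $\eta>0$ such that
$f$ is good on
\[
T(c)=\{z\in T:|z_1-c|\le\eta\}
\]
for every $c\in\partial G$, and such that $G'$ contains the
$\eta$-neighbourhood of $G$. Choose points $c_1,\dots,c_l$, $l\ge3$,
which divide $\partial G$ into arcs of diameter less than $\eta/2$, and
choose points $p_i\in T_{c_i}$. Let
\[
\ell_i=\{\lambda c_i:\lambda\ge1\},\qquad
S=G\cup\ell_1\cup\dots\cup\ell_l .
\]
Each of the $l$ components $P$ of $\C\setminus S$ is bounded by one of
the arcs and by two rays.

For $\zeta\in\ell_i$ put $\tau(\zeta)=\min\{1,2|\zeta-c_i|/\eta\}$.
Define a continuous map $\psi_0$ on $X_S$ by
\[
\psi_0(z)=
\begin{cases}
z&\text{if }z_1\in G,\\
(1-\tau(z_1))\,z+\tau(z_1)\,p_i&\text{if }z_1\in\ell_i .
\end{cases}
\]
Let $z\in X_{\ell_i}$. If $\tau(z_1)=1$, then $\psi_0(z)=p_i$. Otherwise
$|z_1-c_i|<\eta/2$, and so $z\in T$. In both cases $\psi_0(z)$ lies in
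the convex set $T$, and its first coordinate is within $\eta/2$ of
$c_i$. Therefore $\psi_0(X_S)\subset T$, and for each $P$ there is an
$i$ with $\psi_0(X_{\partial P})\subset T(c_i)$.

Fix a closed disc $H$ about $0$ whose interior contains $G$ and the
projection of $X$ to the first coordinate. We have
$\psi_0(z)=q(z_1)z+\rho(z_1)$, where $q:S\to\C$ and $\rho:S\to\C^N$ are
continuous and are constant on $G$. The set $S\cap H$ has connected
complement and the same interior as $G$. By Mergelyan's theorem,
$\psi_0$ is a uniform limit on $X_S$ of polynomial maps $\psi$. If
$\psi$ is close enough to $\psi_0$, then $g=f\circ\psi$ is holomorphic
on $X_S$ and as close to $f$ on $X_G$ as we wish. By
lemma~\ref{le-good}(1),(2), it is also good on every $X_{\partial P}$.
Fix such a map $g$.

\emph{Step 2: the chambers.}
The planar sets $S\cap H$ and $\partial P\cap H$ are polynomially
convex, hence so are $X_S$ and $X_{\partial P}$. Apply
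lemma~\ref{le-spray}(1) to $g$ and $X_S$, obtaining $s:V\times W\to Y$
and $E$. By lemma~\ref{le-good}(2),(3), each $X_{\partial P}\times\{0\}$
has a compact neighbourhood $L_P$ on which $s$ is a uniform limit of
maps $s_P$, holomorphic on a fixed polydisc containing $X\times\{0\}$.

For $\delta>0$ let
\[
A=\{z\in X:\dist(z_1,S)\le2\delta\},\qquad
B=\{z\in X:\dist(z_1,S)\ge\delta\}.
\]
Then $A\cup B=X$, and $B$ is the disjoint union of the compact sets
$B_P$. Fix $\delta$ so small that $A\subset V$ and that
$(A\cap B_P)\times\{0\}$ lies in the interior of $L_P$ for every $P$.
The sets $A$, $B$, $A\cap B$ are intersections of $X$ with preimages of
planar compact sets, so they have bases of Stein neighbourhoods. Thus
$A\times\{0\}$ and $B\times\{0\}$ satisfy the assumptions of the
Splitting Theorem in $\C^{N+\nu}$.

Put $s'=s_P$ where $z_1\in P$. This map is holomorphic on a fixed
neighbourhood of $B\times\{0\}$. It can be taken arbitrarily close to
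$s$ on a fixed neighbourhood of $(A\cap B)\times\{0\}$.

\emph{Step 3: gluing.}
For $(z,t)$ near $(A\cap B)\times\{0\}$, the maps
$E_z\ni e\mapsto s(z,t+e)$ are biholomorphic on a neighbourhood of $0$
of uniform size. By the implicit function theorem, the equation
\[
s'(z,t+e)=s(z,t),\qquad e\in E_z,
\]
has a unique small solution $e(z,t)$ if $s'$ is close to $s$. This
solution is holomorphic on a fixed neighbourhood of
$(A\cap B)\times\{0\}$ and tends uniformly to $0$ as $s'\to s$. By the
Cauchy estimates, $\gamma(z,t)=(z,t+e(z,t))$ is injective on a smaller
fixed neighbourhood $\widetilde C$.

The Splitting Theorem yields $\alpha$ and $\beta$ close to the identity
with $\gamma\circ\alpha=\beta$ near $(A\cap B)\times\{0\}$. There we have
\[
s\circ\alpha=s'\circ\gamma\circ\alpha=s'\circ\beta .
\]
Hence $s(\alpha(z,0))$ for $z$ near $A$ and $s'(\beta(z,0))$ for $z$
near $B$ define one map, holomorphic on $X$. As $s'\to s$, it tends to
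$s(\cdot,0)=g$ uniformly on $A\supset X_G$.
\end{proof}

\section{Polydiscs}

\begin{proposition}\label{prop-poly}
Let $k\ge1$ and let $f$ be a map to $Y$, holomorphic on $\cD^k$. Assume
that $f(c,\cdot)$ is good on $\cD^{k-1}$ whenever $|c|=1$.

Then $f$ is good on $\cD^k$.
\end{proposition}
\begin{proof}
Let $s$ be a thickening of $f$ and let $N=k+n$. For $|c|=1$,
lemma~\ref{le-good} shows that $s$ is good on a compact neighbourhood of
$\{c\}\times\cD^{k-1}\times\{0\}$. By compactness of the circle there
are $b>1$ and $\delta>0$ such that $s$ is holomorphic on
$T=\cD_b^k\times\cD_\delta^n$ and good on $T_c$ for $1\le|c|\le b$.
After rescaling the last $n$ variables we have $T=\cD_b^N$. Fix $a$ with
$1<a<b$. By lemma~\ref{le-spray}(3) it suffices to show that $s$ is
approximable on $\Delta_a^N$.

Let $L\subset\Delta_a^N$ be compact and let $R>a$. Take $\xi$ from
lemma~\ref{le-trap}, with $m$ so large that in addition
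$\xi(L)\subset\Delta_a^N$ and $s\circ\xi$ is close to $s$ on $L$. The
set $X=\xi(\cD_R^N)$ is polynomially convex, and
\[
\{z\in X:|z_1|\le b\}\subset T .
\]
Prop.~\ref{prop-ext} with $G=\cD_a^1$ gives a map $F$ which is
holomorphic on $X$ and close to $s$ on $X_G\supset\xi(L)$. Then
$F\circ\xi$ is holomorphic on $\cD_R^N$ and close to $s$ on $L$.
\end{proof}

\begin{proposition}\label{prop-points}
Assume that all points of $Y$ outside a set $Z$ of vanishing
$(2n-1)$-dimensional Hausdorff measure are good.

Then every map to $Y$ which is holomorphic on a closed polydisc is good
on it.
\end{proposition}
\begin{proof}
We first show that every $y\in Y$ is good. Identify a neighbourhood of
$y$ with a Euclidean ball about $0\in\C^n$. The map
$z\mapsto(\|z\|_2,[z])$ from the punctured ball to
$(0,\infty)\times\P_{n-1}$ is locally Lipschitz, and its target has real
dimension $2n-1$. So the image of $Z$ has measure zero, and there is a
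small $v\ne0$ such that $cv\notin Z$ for all $c$ with $|c|=1$. By
prop.~\ref{prop-poly} with $k=1$, the map $\zeta\mapsto\zeta v$ is good
on the closed unit disc. By lemma~\ref{le-good}(2), its centre $y$ is a
good point.

For unit polydiscs the assertion now follows from prop.~\ref{prop-poly}
by induction on the dimension. The general case follows by an affine
change of coordinates.
\end{proof}

\section{Convex sets}\label{sect-convex}

\begin{proposition}\label{prop-oka}
Under the assumption of prop.~\ref{prop-points}, $Y$ is Oka.
\end{proposition}
\begin{proof}
We prove the following statement by induction on $k$.
\begin{itemize}
\item[$(*_k)$]
If $K\subset\C^k$ is compact and convex and $\Pi$ is a closed polydisc
of any dimension, then every map to $Y$ which is holomorphic on
$K\times\Pi$ is good on $K\times\Pi$.
\end{itemize}
Statement $(*_0)$ is prop.~\ref{prop-points}. Assume $(*_{k-1})$.

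First we remove one face. Let $Q\subset\C^k$ be compact and convex, let
$\lambda$ be a non-constant complex affine function, and suppose that
$K=Q\cap\{\Re\lambda\le0\}$ has interior points. We claim that every $f$
holomorphic on $K\times\Pi$ is a uniform limit there of maps holomorphic
on $X=Q\times\Pi$.

We may assume $\lambda=z_1$. Let $G$ be the projection of $K$ to the
first coordinate, so that $X_G=K\times\Pi$. For small $\eta>0$ the map
$f$ is holomorphic on the convex set $T=X\cap\{\Re z_1\le\eta\}$. For
$c\in\partial G$, the slice $T_c$ is the product of $\{c\}$, a non-empty
compact convex subset of $\C^{k-1}$, and $\Pi$. So $f$ is good on $T_c$
by $(*_{k-1})$, and the claim follows from prop.~\ref{prop-ext}.

Now let $K\subset\C^k$ be any compact convex set and let $f$ be
holomorphic on $K\times\Pi$. After enlarging $K$ slightly, we may assume
that it has interior points and is the intersection of a closed polydisc
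$Q$ with finitely many real half-spaces. Removing these one at a time,
we approximate $f$ on $K\times\Pi$ by maps holomorphic on the polydisc
$Q\times\Pi$. By prop.~\ref{prop-points} and lemma~\ref{le-good}(3),
$f$ is therefore a uniform limit on $K\times\Pi$ of maps holomorphic on
any prescribed larger polydisc.

The dimension of $\Pi$ was arbitrary. So the last conclusion applies to
a thickening of $f$ on $K_1\times\Pi_1\times\cD_\delta^n$, where $K_1$
is a small convex neighbourhood of $K$, $\Pi_1$ is a slightly larger
polydisc, and $\delta$ is small. Lemma~\ref{le-spray}(3) gives $(*_k)$.

Finally let $f$ be holomorphic on a compact convex set
$K\subset\Delta_R^k$, and let $\varepsilon>0$. By what we have shown,
there are maps $f_j$, $j\ge1$, holomorphic on $\cD_{R+j}^k$, such that
$f_1$ is $\varepsilon/2$-close to $f$ on $K$ and $f_{j+1}$ is
$2^{-j-1}\varepsilon$-close to $f_j$ on $\cD_{R+j}^k$. They converge to
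a holomorphic map $\C^k\to Y$ which is $\varepsilon$-close to $f$ on
$K$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th-main}]
The implications $(1)\Rightarrow(2)$ and $(3)\Rightarrow(4)$ are
trivial. Assume (2). An entire map which is close to a local
parametrization of $Y$ at $y$ takes the value $y$ at a point where it
has rank $n$. This gives (3). Since points at which $Y$ is dominable are
good, prop.~\ref{prop-oka} gives $(4)\Rightarrow(1)$. The implication
$(1)\Rightarrow(5)$ is \cite[Theorem 1.1]{F3}.

It remains to prove $(5)\Rightarrow(4)$. Let $F:\C^N\to Y$ be
surjective. The analytic set where $F$ has rank less than $n$ is a
countable union of locally closed complex submanifolds, on each of which
the restriction of $F$ has constant rank less than $n$. Its image $Z$ is
therefore a countable union of locally closed complex submanifolds of
dimension less than $n$, and has vanishing $(2n-1)$-dimensional measure.
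Every $y\notin Z$ has a preimage at which $F$ has rank $n$. Restricting
$F$ to a suitable affine subspace shows that $Y$ is dominable at $y$.
\end{proof}

\begin{proof}[Proof of the corollary]
In the first and the last case $Y$ is strongly dominable. In the second
case it satisfies condition (5) of the theorem, and in the third case
condition (4).
\end{proof}

\begin{example}[cf.~\cite{F2}]\label{ex-cap}
Let $n\ge2$ and let $D\subset\C^n$ be a closed discrete set which meets
the image of every non-degenerate holomorphic map $\C^n\to\C^n$
(\cite{RR}, \cite{W}). Then $\C^n\setminus D$ satisfies
$\mathrm{CAP}_{n-1}$, but is not Oka.
\end{example}
\begin{proof}
It is nowhere dominable, hence not Oka. A map on a compact convex subset
of $\C^{n-1}$ can be approximated by a polynomial map. The image of the
latter has measure zero, so almost all of its translates miss the
countable set $D$.
\end{proof}

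\begin{example}\label{ex-dom}
Let $U\subset\C^2$ be a Fatou--Bieberbach domain which is not dense, and
let $B$ be a Euclidean ball which meets $U$ and has a boundary point
$p\notin\overline U$. Then $Y=U\cup B$ is dominable at all points of
$U$, but is not Oka.
\end{example}
\begin{proof}
Let $\lambda$ be affine with $\lambda(p)=0$ and $\Re\lambda<0$ on
$\overline B\setminus\{p\}$. For small $\varepsilon>0$, the function
equal to $\max\{\Re\lambda+\varepsilon,0\}$ on $B$ and to $0$ on $U$ is
well defined, bounded, plurisubharmonic and non-constant. Hence $Y$ is
not a holomorphic image of any $\C^N$.
\end{proof}

\section{Discrete sets with Oka complements}\label{sect-discrete}
In this section $n\ge2$, and $Jh$ denotes the Jacobian determinant of
$h$. We pinch a compact set along many parallel hyperplanes. Ramified
maps can pass through the pinches, but open maps cannot.

\begin{lemma}\label{le-pinch}
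Let $B\subset\C^n$ be compact, $r,\varepsilon>0$ and $0<s<s'$. Then
there is a polynomial map $\Psi:\C^n\to\C^n$ with the following
properties, where $C=\cD_r^n\cup\Psi(B)$.
\begin{enumerate}
\item
If $|z|\le r$ or $|\Psi(z)|\le r$, then $|\Psi(z)-z|<\varepsilon$.
\item
If $h:\Delta_{s'}^n\to\C^n$ is an open holomorphic map with image in $C$
and $|h(0)|\le r$, then $|h|\le6r$ on $\cD_s^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\varepsilon<r$. Let $a=2r$, $b=3r$ and
$B\subset\cD_R^n$. Take $\xi$ from lemma~\ref{le-trap}, such that $\xi$
and $\xi^{-1}$ are $\varepsilon/2$-close to the identity on
$\cD_{3r/2}^n$. For a power $l$ of $2$ put
\[
\Theta(w_1,w')=\bigl(w_1,\,(1-(w_1/a)^l)\,w'\bigr),\qquad
\Psi=\Theta\circ\xi .
\]
As $l\to\infty$, the factor $1-(w_1/a)^l$ tends to $1$ uniformly for
$|w_1|\le3r/2$. Hence for large $l$ we have
$|\Theta(w)-w|<\varepsilon/2$ whenever $|w|\le3r/2$ or
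$|\Theta(w)|\le r$. Applied to $w=\xi(z)$, this gives (1).

Let $\Lambda_l=\{c\in\C:c^l=a^l\}$. For $c\in\Lambda_l$ the slice $C_c$
contains at most one point. Since $n\ge2$, the first component $h_1$ of
a map as in (2) omits $\Lambda_l$. Moreover $|h_1|$ has a bound
independent of $l$ and $h$, because $\Theta$ preserves the first
coordinate.

We claim that, for large $l$, all these maps satisfy $|h_1|<a$ on
$\cD_s^n$. Otherwise Montel's theorem gives a limit function $u$ with
$|u(0)|\le r$ and $|u|\ge a$ at some point of $\cD_s^n$. The image of
$u$ is open and connected, so it contains an arc of the circle $|c|=a$,
and thus a point of some $\Lambda_l$. The sets $\Lambda_l$ increase with
$l$, so this contradicts Hurwitz's theorem.

Finally, if $w\in\xi(B)$ and $|w_1|\le a$, then $|w|\le b$ by
lemma~\ref{le-trap}, and so $|\Theta(w)|\le2b=6r$. This proves (2).
\end{proof}

The next lemma is the normal family argument of \cite[Lemma 4.3]{RR} and
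\cite[Lemma 3]{W}, adapted to locally biholomorphic maps.

\begin{lemma}\label{le-net}
In the situation of lemma~\ref{le-pinch}, let $C\subset\Delta_{r'}^n$.
Then there is a finite set $E\subset\Delta_{r'}^n\setminus C$ such that
every locally biholomorphic map
\[
h:\Delta_{s'}^n\to\Delta_{7r'}^n\setminus E
\quad\text{with}\quad|h(0)|\le r,\quad|Jh(0)|\ge1
\]
satisfies $|h|<7r$ on $\cD_s^n$.
\end{lemma}
\begin{proof}
Take an increasing sequence of finite subsets of
$\Delta_{r'}^n\setminus C$ with dense union. Suppose that the assertion
fails for each of them, and let $h_i$ be corresponding maps. A
subsequence converges to a map $h$ with $|h(0)|\le r$, $|Jh(0)|\ge1$ and
$|h|\ge7r$ at some point of $\cD_s^n$.

By Hurwitz's theorem $Jh$ has no zeros. So $h$ is open, and each of its
values is taken by almost all maps of the subsequence. It follows that
$h$ omits the dense set, and hence all of $\Delta_{r'}^n\setminus C$.
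Its image is connected and meets $C$, so it lies in $C$. This
contradicts lemma~\ref{le-pinch}(2).
\end{proof}

\begin{proof}[Proof of theorem~\ref{th-discrete}]
Let $Q_1,Q_2,\dots$ be a list of the open polydiscs in $\C^n$ with
rational centres and radii, in which each occurs infinitely often. Let
$s_j=j/(j+1)$. We construct radii $r_j$ and finite sets
$D_j\subset\Delta_{r_j}^n$, starting from $r_1=1$ and $D_1=\emptyset$.

Suppose that $r_j$ and $D_j$ are given. The complement of a finite set
in $\C^n$ is Oka (\cite{Gr}, \cite[\S5.6]{F4}). So we can choose a
holomorphic map $F_j:\C^n\to\C^n\setminus D_j$ which, in case
$\overline{Q_j}\cap D_j=\emptyset$, is $1/j$-close to the identity on
$Q_j$. Apply lemma~\ref{le-pinch} with
\[
B=F_j(\cD_j^n),\qquad r=r_j,\qquad s=s_j,\qquad s'=s_{j+1},
\]
and with $\varepsilon$ smaller than $1/j$ and than $\dist(B,D_j)$. We
obtain $\Psi_j$ and $C_j$. By part (1) of that lemma, $\Psi_j(B)$ misses
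$D_j$. Choose $r_{j+1}>r_j+1$ with $C_j\subset\Delta_{r_{j+1}}^n$. Let
$E_j$ be the set given by lemma~\ref{le-net} for $r'=r_{j+1}$, and put
$D_{j+1}=D_j\cup E_j$.

Since $E_j$ misses $\cD_{r_j}^n$, the set $D=\bigcup_jE_j$ is closed and
discrete. Let $Y=\C^n\setminus D$.

The set $\Psi_j(F_j(\cD_j^n))$ misses $D_j$. It lies in $C_j$, so it
also misses $E_i$ for all $i\ge j$. Thus $\Psi_j\circ F_j$ maps
$\Delta_j^n$ to $Y$. Let $Q$ be a polydisc from the list with
$\overline Q\subset Y$. Along the indices $j$ with $Q_j=Q$, the maps
$\Psi_j\circ F_j$ tend to the identity uniformly on $Q$. Hence the
inclusion $Q\to Y$ is approximable, and all points of $Q$ are good. Such
polydiscs cover $Y$, so $Y$ is Oka by prop.~\ref{prop-oka}.

Now suppose that $h:\C^n\to Y$ is locally biholomorphic. Fix $i$ with
$|h(0)|\le r_i$. For all large $\lambda$, the map
$h_\lambda(z)=h(\lambda z)$ satisfies $|Jh_\lambda(0)|\ge1$. For each
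such $\lambda$, the inequality
\[
|h_\lambda|<7r_j\quad\text{on }\cD_{s_j}^n
\]
holds for all large $j$, because $s_j<1$ and $r_j\to\infty$. By the
choice of $E_j$ it passes from $j+1$ to $j$ as long as $j\ge i$. So it
holds for $j=i$. Letting $\lambda\to\infty$ shows that $h$ is bounded,
hence constant, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF}
A.~Alarc\'on, F.~Forstneri\v c:
Oka-1 manifolds. arXiv:2303.15855.
\bibitem{ADGWX}
S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang, S.-Y.~Xie:
Oka manifolds are ubiquitous. arXiv:2610.10493.
\bibitem{F1}
F.~Forstneri\v c:
Noncritical holomorphic functions on Stein manifolds.
Acta Math. 191 (2003), 143--189.
\bibitem{F2}
F.~Forstneri\v c:
Runge approximation on convex sets implies the Oka property.
Ann. of Math. 163 (2006), 689--707.
\bibitem{F3}
F.~Forstneri\v c:
Surjective holomorphic maps onto Oka manifolds.
In: Complex and Symplectic Geometry, Springer INdAM Ser. 21 (2017), 73--84.
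\bibitem{F4}
F.~Forstneri\v c:
Stein Manifolds and Holomorphic Mappings. 2nd ed., Springer, 2017.
\bibitem{FL}
F.~Forstneri\v c, F.~L\'arusson:
Holomorphic flexibility properties of compact complex surfaces.
Int. Math. Res. Not. (2014), 3714--3734.
\bibitem{Gl}
J.~Globevnik:
A bounded domain in $\C^N$ which embeds holomorphically into $\C^{N+1}$.
Ark. Mat. 35 (1997), 313--325.
\bibitem{Gr}
M.~Gromov:
Oka's principle for holomorphic sections of elliptic bundles.
J. Amer. Math. Soc. 2 (1989), 851--897.
\bibitem{K}
Y.~Kusakabe:
Elliptic characterization and localization of Oka manifolds.
Indiana Univ. Math. J. 70 (2021), 1039--1054.
\bibitem{RR}
J.-P.~Rosay, W.~Rudin:
Holomorphic maps from $\C^n$ to $\C^n$.
Trans. Amer. Math. Soc. 310 (1988), 47--86.
\bibitem{Siu}
Y.-T.~Siu:
Every Stein subvariety admits a Stein neighborhood.
Invent. Math. 38 (1976), 89--100.
\bibitem{St}
B.~Stens\o nes:
Fatou--Bieberbach domains with $C^\infty$-smooth boundary.
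Ann. of Math. 145 (1997), 365--377.
\bibitem{W}
J.~Winkelmann:
Large discrete sets in Stein manifolds. arXiv:math/9808087.
\end{thebibliography}
\end{document}
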